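\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,geometry}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{defi}{Definition}
\theoremstyle{remark}
\newtheorem{ex}[defi]{Example}
\newtheorem{rem}[defi]{Remark}
\theoremstyle{plain}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{cor}[defi]{Corollary}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{fact}[defi]{Theorem}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}

\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\tN}{\widetilde{\mathcal N}}
\newcommand{\bO}{\mathbb O}
\newcommand{\bc}{\mathbf c}
\newcommand{\one}{\mathbf 1}
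\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Perv}{Perv}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\Mod}{mod}

\title[Diagram algebras for all Springer fibers]{Slodowy varieties and affine Kazhdan--Lusztig cells:\\ diagram algebras for all Springer fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every nilpotent element of a complex simple Lie algebra we describe the equivariant derived category of the resolved Slodowy slice by a left cell in the Hecke category of the Langlands dual loop group. The algebra of Soergel diagrams of the cell, modulo negligible diagrams, is the Ext algebra of the simple exotic sheaves on the Springer fiber. For even nilpotent elements we give generators of the negligible ideal. It follows that the cell 2-representations of affine Weyl groups are Koszul and symmetric. We also embed the graded derived category of perverse sheaves on any partial flag variety into that of coherent sheaves on a dual Slodowy variety. For isotropic Grassmannians this establishes, in corrected form, a duality predicted by Stroppel and Wilbert.
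\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and summary}
Let $G$ be a simple, simply connected complex algebraic group with Lie algebra $\g$, and let $\tN\to\cN$ be the Springer resolution. Fix an $\mathfrak{sl}_2$-triple $(e,h,e^-)$ in $\g$, with centralizer $Q\subseteq G$. The Slodowy slice is $S=e+\g^{e^-}$, and the \emph{Slodowy variety} is $\Lambda=\tN\times_\g S$. It is smooth and symplectic and contains the Springer fiber $\cB_e$. We put $a=\dim\cB_e$, so that $\dim\Lambda=2a$.

When $e$ has two Jordan blocks and $\g$ has type $C$ or $D$, Stroppel and Wilbert \cite{SW19} described the homology of $\cB_e$ by cup diagrams. Its graded pieces turned out to be Kazhdan--Lusztig cell modules. The same diagrams define the arc algebra of type $D$, which governs perverse sheaves on isotropic Grassmannians \cite{ES16}. To explain this, they predicted in \cite[\S1.6]{SW19} a Koszul-type duality between these perverse sheaves and exotic coherent sheaves on the Slodowy variety of the Langlands dual group.

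The general question behind this prediction is which diagram algebra governs coherent sheaves near an arbitrary Springer fiber. We answer it for every nilpotent element in every Lie type. The algebra is cut out of the affine Hecke category of the dual group by a left cell (Theorems~\ref{thmA}--\ref{thmC}). We then use the finite Hecke category to prove the predicted duality, suitably corrected, for all partial flag varieties (Theorem~\ref{thmD}).

\subsection{Cell categories and exotic sheaves}\label{sec:defs}
Let $W_0$ be the Weyl group of $G$ and $W$ its semidirect product with the weight lattice. Write $W^0$ for the set of $x\in W$ which are shortest in $xW_0$. The \emph{Hecke category} $\cH$ consists of the Iwahori-equivariant semisimple complexes on the affine flag variety of the dual group $G^\vee$. It is monoidal under convolution $*$, with unit $\one$. Its indecomposable objects are the shifts $B_x[n]$ of the intersection complexes, $x\in W$, and $\End(B_x)=\C$. Every object $X$ has a two-sided dual $X^\vee$, and $B_x^\vee=B_{x^{-1}}$. We write $h_{x,y,z}\in\mathbb Z[v^{\pm1}]$ for the graded multiplicity of $B_z$ in $B_x*B_y$. The category $\cH$ is presented by the planar diagrams of Elias and Williamson, with the elements of length zero adjoined \cite{EW16}, \cite[Part~III]{RW18}.

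The following is the cell 2-representation of Mazorchuk and Miemietz \cite{MM14}.

\begin{defi}
Let $\Gamma\subseteq W$ be a left cell. Let $\cH_\Gamma\subseteq\cH$ be the full additive subcategory generated by the summands of all $X*B_x$ with $X\in\cH$ and $x\in\Gamma$. Consider the ideals of $\cH_\Gamma$ which are stable under left convolution with $\cH$ and contain no $\mathrm{id}_{B_x}$ with $x\in\Gamma$. Their sum is again such an ideal, and we call its elements \emph{negligible}. The \emph{cell category} $\cC_\Gamma$ is the quotient of $\cH_\Gamma$ by the negligible morphisms.
\end{defi}

On the coherent side, Bezrukavnikov and Mirkovi\'c \cite{BM13} constructed a tilting bundle on $\Lambda$. It defines the \emph{exotic} $t$-structure, also on equivariant sheaves. By a \emph{simple exotic sheaf} we mean a simple object of the heart which is supported on $\cB_e$. By a theorem of Bezrukavnikov \cite{Bez16}, $\cH$ acts on the derived category of $\Lambda$. We denote this action by a dot.

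Let $\bc$ be the two-sided cell attached to $e$ by Lusztig \cite{Lus89}. The left cells $\Gamma\subseteq\bc$ correspond to the $Q$-orbits of indecomposable summands $\cE_\Gamma$ of the tilting bundle, see Lemma~\ref{lem:cells}. The stabilizer of $\cE_\Gamma$ in $Q$ has a central extension $Q_\Gamma$ by $\C^*$ which acts on $\cE_\Gamma$. Let $\Coh_\Gamma(\Lambda)$ be the category of $Q_\Gamma$-equivariant coherent sheaves on which this central $\C^*$ has weight one. The main case is the \emph{canonical left cell} of \cite{LX88}, for which
\[
\Gamma=\bc\cap W^0,\qquad \cE_\Gamma=\cO_\Lambda,\qquad \Coh_\Gamma(\Lambda)=\Coh^Q(\Lambda).
\]

\subsection{The duality}

\begin{introthm}\label{thmA}
Let $\Gamma\subseteq\bc$ be a left cell with Duflo involution $d$. The functor $X\mapsto X\cdot\cE_\Gamma[a]$ induces an $\cH$-linear, fully faithful functor $\cC_\Gamma\to D^b\Coh_\Gamma(\Lambda)$. The images $L_x$ of the $B_x$, $x\in\Gamma$, are exactly the simple exotic sheaves. Hence there is an isomorphism of graded algebras
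\[
\bigoplus_{x,y\in\Gamma,\ n\in\mathbb Z}\Hom_{\cC_\Gamma}(B_x,B_y[n])\;\cong\;\bigoplus_{x,y\in\Gamma}\Ext^*(L_x,L_y).
\]
Moreover, $\sum_n\dim\Ext^n(L_x,L_y)\,v^n=v^a\,h_{x^{-1},y,d}$.
\end{introthm}

To pass to derived categories we need a grading. Let $t\in\C^*$ act on $\tN$ by dilation with $t^2$, and on $\Lambda$ through $(t^{-h},t)\in G\times\C^*$. We also write $t$ for the identity character, and put
\[
\cG\{1\}=\cG\otimes t^{-1}[1].
\]
A superscript $\mathrm{gr}$ on $\Coh$ indicates additional equivariance for this action. Let $\Mod\cC_\Gamma$ be the category of contravariant linear functors from $\cC_\Gamma$ to vector spaces whose values on the $B_x[n]$ have finite total dimension. It contains $\cC_\Gamma$ as its projective objects. We write $\mathsf S_x$ for the simple top of $B_x$.

\begin{introthm}\label{thmB}
There is an equivalence
\[
D^b(\Mod\cC_\Gamma)\;\cong\;D^b\Coh^{\mathrm{gr}}_\Gamma(\Lambda)
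\]
which sends $B_x[n]$ to $L_x\{n\}$ and $\mathsf S_d$ to $\cE_\Gamma\{2a\}$. It identifies $K^b(\cC_\Gamma)$ with the complexes supported on the Springer fiber. The category $\cC_\Gamma$ is Koszul. For the canonical left cell, the Yoneda algebra of $\mathsf S_d$ is $\C[S\cap\cN]^Q$.
\end{introthm}

There is a finite test for negligibility, see Remark~\ref{rem:test}. If $e$ is even, the negligible ideal has a much simpler description. This covers all distinguished nilpotent elements, and all two-block elements of types $C$ and $D$. Let $\bO_x$ be the nilpotent orbit attached to the two-sided cell of $x$.

\begin{introthm}\label{thmC}
Let $e$ be even and $\Gamma=\bc\cap W^0$. A morphism in $\cH_\Gamma$ is negligible if and only if it factors in $\cH$ through a direct sum of objects $B_x[n]$, each with $x\notin W^0$ or $e\notin\overline{\bO}_x$.
\end{introthm}

\begin{ex}
Let $e\in\mathfrak{sp}_{2n}$ have Jordan type $(2n-2,2)$, $n\geq3$. Then $\Lambda$ resolves a Kleinian singularity of type $D_{n+1}$, and $W$ has Coxeter type $\widetilde B_n$. Up to elements of length zero, $\bc$ consists of the nontrivial elements with a unique reduced expression. For the canonical left cell, the formula in Theorem~\ref{thmA} gives two copies of the Cartan matrix of the zigzag algebra of type $\widetilde D_{2n}$. For the left cell of the reflection at the outer end of the double bond, it gives two copies of type $\widetilde D_{n+1}$. These are the McKay graphs of the singularity with and without its involution. The two copies correspond to the characters of the center of $G$.
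\end{ex}

\subsection{Applications}

\subsubsection*{Cell 2-representations}
The definition of $\cC_\Gamma$ makes sense for finite and for non-extended affine Weyl groups. We call a cell category \emph{symmetric of degree $2a$} if there are linear forms $\mathrm{tr}\colon\Hom(B_x,B_x[2a])\to\C$ such that the pairings $(f,g)\mapsto\mathrm{tr}(gf)$ are perfect and symmetric.

\begin{cor}\label{cor:cells}
Every cell category of an irreducible finite or affine Weyl group is a full subcategory of a category $D^b\Coh_\Gamma(\Lambda)$, and is symmetric of degree $2a$. In the affine case it is Koszul.
\end{cor}

\subsubsection*{Partial flag varieties and arc algebras}
Let $J$ be a set of simple reflections of $W_0$. It determines a Levi subgroup $G_J\subseteq G$, with connected center $T_J$, and a parabolic subgroup $P_J^\vee\subseteq G^\vee$. Let $\Perv(G^\vee/P_J^\vee)$ be the category of Schubert-constructible perverse sheaves, and $\Perv^{\mathrm{gr}}$ its Koszul graded version \cite{BGS96}.

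\begin{introthm}\label{thmD}
Let $e$ be regular nilpotent in the Lie algebra of $G_J$. There is a fully faithful triangulated functor
\[
D^b\Perv^{\mathrm{gr}}(G^\vee/P_J^\vee)\longrightarrow D^b\Coh^{T_J\times\C^*}(\Lambda)
\]
which turns the grading shift into $\{1\}$. It identifies the endomorphism algebra of a projective generator with the $T_J$-equivariant Ext algebra of its image. If $e$ is special, the indecomposable projective-injective objects go to shifts of simple exotic sheaves, and $T_J$ acts trivially on the ordinary Ext groups between these.
\end{introthm}

Take $J$ of type $A_{m-1}$ in $\mathrm{Spin}_{2m}$, or of type $A_{m-2}$ in $\mathrm{Sp}_{2m-2}$ with $G_J=\mathrm{GL}_{m-1}$. Then $e$ is special, and $G^\vee/P_J^\vee$ is the isotropic Grassmannian of type $D_m$ or $B_{m-1}$. In both cases the perverse sheaves are the modules over the arc algebra $\mathbb D_m$, see \cite[Theorem~9.1, \S9.7]{ES16}. This gives:

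\begin{cor}\label{cor:arc}
Let $e$ have Jordan type $(m,m)$ in $\mathfrak{so}_{2m}$ or $(m-1,m-1)$ in $\mathfrak{sp}_{2m-2}$, where $m\geq4$. Then $\mathbb D_m$ is an equivariant Ext algebra on $\Lambda$, and the bounded derived category of graded $\mathbb D_m$-modules embeds fully into $D^b\Coh^{T_J\times\C^*}(\Lambda)$. The endomorphism algebra of the projective-injective modules is an ordinary Ext algebra of shifted simple exotic sheaves on the Springer fiber.
\end{cor}

\begin{rem}
The wording in \cite[\S1.6]{SW19} asks for an equivalence of $\Perv$ with the exotic heart supported on $\cB_e$. For the $t$-structure of \cite{BM13} this is impossible, since that heart has no nonzero projective object when $a>0$. Corollary~\ref{cor:arc} is the Koszul dual statement: projective objects, when also injective, go to simple ones. The other projectives require sheaves of noncompact support.
\end{rem}

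\subsection{Relation to earlier work}
For $e=0$ and the canonical cell, Theorems~\ref{thmA} and~\ref{thmB} amount to results of \cite{ABG04}, \cite{Bez06} and \cite{AB09}. For subregular $e$ they reflect the McKay correspondence \cite{KV00}, \cite{HK01}. Ext groups on two-block Springer fibers of type $A$ were related to arc algebras in \cite{SWe12} and \cite{AN16}. Webster \cite{Web22} describes tilting algebras in type $A$ by a different diagram calculus.

For general $e$, the asymptotic ring of $\bc$ is described in \cite{BO04}. The abelian subquotient of perverse sheaves attached to $\bc$ is described in \cite{Bez16}, \cite{BL23}, and the groups $Q_\Gamma$ are studied in \cite{Hoa24}, \cite{Based}. To our knowledge, the Ext algebra on $\Lambda$ had not been identified with a cell category. The formula with $h_{x^{-1},y,d}$ and the use of a morphism $\one\to B_d[a]$ have counterparts for finite Coxeter groups in \cite{MMMTZ}, where the cell algebras are shown to be weakly symmetric.

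Theorem~\ref{thmD} is close in spirit to \cite{Web11} and \cite{Los17}, which relate category $\cO$ to quantizations of $\Lambda$. Our proof uses no quantization. Its bounds on torus weights are modeled on stable envelopes \cite{MO19}.

All our proofs rest on the theorems of \cite{BM13} and \cite{Bez16} stated in Section~\ref{sec:recall}. The main new observation is that $\cE_\Gamma$ is projective in the exotic heart, so that rigidity of $\cH$ reduces fullness to the construction of a single morphism.

\subsection*{Notation and conventions}
Coefficients are complex, and we fix an isomorphism $\overline{\mathbb Q}_\ell\cong\C$. Functors on coherent sheaves, including fibers, are derived. Supports are set-theoretic. We use the following standard fact \cite{Kel94}: if $\cP$ is a full additive subcategory of a derived category with $\Hom(\cP,\cP[k])=0$ for all $k\neq0$, then the triangulated category generated by $\cP$ is $K^b(\cP)$.

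\section{The Hecke action on a Slodowy variety}

\subsection{Recollections}\label{sec:recall}

\begin{fact}[{\cite[\S1.5, \S5.3, \S5.5, \S6]{BM13}}]\label{fact:BM}
There is a $G\times\C^*$-equivariant tilting bundle $\cE$ on $\tN$ with $\cO$ as a direct summand. Put $\cA=\End(\cE)^{\mathrm{op}}$ and $A=\cA\otimes_{\C[\g]}\C[S]$. Then $\RHom(\cE,-)$ gives equivalences
\[
D^b\Coh(\tN)\cong D^b(\cA\text{-}\mathrm{mod}),\qquad D^b\Coh(\Lambda)\cong D^b(A\text{-}\mathrm{mod}),
\]
and their equivariant analogs. The indecomposable summands of $\cE|_\Lambda$ admit $\C^*$-equivariant structures for which the endomorphism algebra of their sum is Koszul, with weight $t^{-n}$ in degree $n$.
\end{fact}

We use these equivalences to identify sheaves and modules.

Let $\bO$ be the orbit of $e$, and let $M$ be an irreducible $Z_G(e)$-equivariant bimodule over the fiber $\cA_e$. It defines a sheaf of bimodules $\mathcal M$ on $\bO$. We write $\IC(\bO,M)$ for its minimal extension as a perverse coherent bimodule \cite{ArB10}. The perversity of an orbit is half its codimension in $\cN$. This is $a$ on $\bO$ and at least $a+1$ on $\partial\bO=\overline\bO\setminus\bO$. The defining conditions of the minimal extension therefore give
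\begin{equation}\label{eq:IC}
\IC(\bO,M)|_{\cN\setminus\partial\bO}=\mathcal M[-a],\qquad R\Gamma_{\partial\bO}\IC(\bO,M)\in D^{\geq a+2}.
\end{equation}

For a simple reflection $s\in W_0$, let $i\colon D_s\hookrightarrow\tN$ be the divisor which is a $\mathbb P^1$-bundle $\pi\colon D_s\to T^*(G/P_s)$. Its normal bundle is $\omega_\pi\otimes t^2$. Let $\cO(\rho)$ be the equivariant line bundle of degree one on the fibers of all these bundles, and set
\begin{equation}\label{eq:theta}
\Theta_s\cG=i_*\bigl(\cO(-\rho)\otimes\pi^*\pi_*(\cO(\rho)\otimes\omega_\pi\otimes i^*\cG)\bigr)\otimes t.
\end{equation}
By Grothendieck duality $\Theta_s$ is self-adjoint, also on graded sheaves.

\begin{fact}[{\cite[Theorems~1, 54, 55]{Bez16}; see also \cite[\S\S5--6]{BL23}, \cite[\S2.5]{BKK23}}]\label{fact:Bez}
The Iwahori-equivariant derived category of the affine flag variety of $G^\vee$ is monoidally equivalent to the derived category of $G$-equivariant dg modules over $\cA\otimes^L_{\C[\g]}\cA^{\mathrm{op}}$ with finitely generated total cohomology, with product $\otimes^L_\cA$. The object $B_x$ goes to $\IC(\bO_x,M_x)$, and $x\mapsto(\bO_x,M_x)$ is a bijection from $W$ to the set of all pairs $(\bO,M)$. For a simple reflection $s\in W_0$, the object $B_s$ acts on sheaves by the functor \eqref{eq:theta}, with the grading forgotten.
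\end{fact}

The morphism $G\times S\to\g$ is smooth, so restriction to $S$ is exact on $G$-equivariant sheaves. By base change, $\cH$ therefore acts on $D^b\Coh^R(\Lambda)$ for every reductive group $R$ with a homomorphism to $Q$.

\subsection{An equivariant Koszul grading}

\begin{lem}\label{lem:grading}
There is a $\C^*$-equivariant structure on $\cE|_\Lambda$, commuting with $Q$, for which $A$ is Koszul and the summand $\cO_\Lambda$ has its standard structure.
\end{lem}
\begin{proof}
Let $\cE_1=\cO_\Lambda,\cE_2,\dots,\cE_k$ be the graded summands from Theorem~\ref{fact:BM}. The quiver of $A$ is connected, since the center of $A$ is the domain $\C[\Lambda]$. In a Koszul grading all arrows have degree one. Hence the graded structures on the $\cE_j$ are unique up to a common twist, and each $g\in Q$ permutes the $\cE_j$ up to a common twist.

Now give $\cE|_\Lambda$ the $Q\times\C^*$-structure restricted from $\tN$. Then $g$ permutes its finitely many isomorphism classes of graded indecomposable summands, so the common twist is trivial. Let $R$ be the finite-dimensional algebra of $\C^*$-equivariant endomorphisms of $\cE|_\Lambda$. For each $n$, the central idempotent of $R/\mathrm{rad}\,R$ belonging to the summands $\cE_j\otimes t^n$, $1\leq j\leq k$, is $Q$-invariant. Since $Q$ is reductive, these idempotents lift to a complete set of orthogonal idempotents in $R^Q$. Twist the image of the $n$th one by $t^{-n}$.
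\end{proof}

We fix this grading and put $\Sigma=A_0=\cA_e/\mathrm{rad}\,\cA_e$. This is a semisimple algebra with an action of $Q$.

\subsection{Left cells}
Let $V$ be a simple $\Sigma$-module. Let $Q_V$ be the group of pairs $(g,u)\in Q\times\mathrm{GL}(V)$ with $u\sigma u^{-1}=g(\sigma)$ on $V$ for all $\sigma\in\Sigma$. It is a central extension of the stabilizer of $V$ by $\C^*$, and it acts on the projective module $P_V=A\otimes_\Sigma V$. Let $\varepsilon\in\Sigma$ be the central idempotent belonging to the $Q$-orbit of $V$. By induction from the stabilizer and Morita equivalence,
\begin{equation}\label{eq:morita}
M\longmapsto M\otimes_\Sigma V
\end{equation}
is an equivalence from $Q$-equivariant $\Sigma$-$\Sigma\varepsilon$-bimodules to $Q_V$-equivariant $\Sigma$-modules of weight one. The simple objects of the latter category are the equivariant simple exotic sheaves.

The parametrization of left cells in the next lemma is known \cite[Proposition~8.25]{BL23}. We include a proof, since we need the other assertions as well.

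\begin{lem}\label{lem:cells}
The set $\Gamma=\{x\in\bc\mid M_x\otimes_\Sigma V\neq0\}$ is a left cell. Every left cell in $\bc$ arises in this way from a unique $Q$-orbit of simple modules. The modules $L_x=M_x\otimes_\Sigma V$, $x\in\Gamma$, list the simple $Q_V$-equivariant $\Sigma$-modules of weight one without repetition. For $B_z\in\cH_\Gamma$ we have
\[
B_z\cdot P_V=\begin{cases}L_z[-a]&\text{if }z\in\Gamma,\\0&\text{otherwise.}\end{cases}
\]
\end{lem}
\begin{proof}
Write $Z_G(e)=Z^u\rtimes Q$ with $Z^u$ unipotent. The group $Z^u$ acts on $\Sigma$ by conjugation through a unique homomorphism $Z^u\to\Sigma^\times$. On an equivariant bimodule, the given action of $Z^u$ differs from this inner action by an action that commutes with $\Sigma$ on both sides. The invariants of the latter action form a nonzero equivariant subbimodule, so on an irreducible object the two actions agree. Thus the $M_x$, $x\in\bc$, list the irreducible $Q$-equivariant $\Sigma$-bimodules. The statement about the $L_x$ follows from \eqref{eq:morita}. The sets $\Gamma$ for the different orbits partition $\bc$.

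By \eqref{eq:IC}, an object $B_z$ with $z\in\bc$ acts on $A$-modules as $M_z\otimes^L_A-\,[-a]$. If $e\notin\overline\bO_z$, then $\overline\bO_z$ misses $S$ and $B_z$ acts as zero.

Suppose that $B_z$ is a summand of $X*B_x$ with $x\in\Gamma$. Convolution does not enlarge supports, so $\bO_z\subseteq\overline\bO$. Hence $B_z$ acts as zero or $z\in\bc$. In the second case $B_z$ kills $P_{V'}$ for all $V'$ not conjugate to $V$, because $B_x$ does. So $z\in\Gamma$. This proves the displayed formula, and shows that $\Gamma$ is a union of left cells.

Finally, let $x,z\in\Gamma$. The contraction $M_x^*\otimes_\Sigma M_x\to\Sigma\varepsilon$ is onto. So $M_z$ occurs in $M_y\otimes_\Sigma M_x$ for some constituent $M_y$ of $M_z\otimes_\Sigma M_x^*$. Now $M_y\otimes_\Sigma M_x$ is the top cohomology of the restriction of $B_y*B_x$ to $S$. Hence a shift of $B_z$ is a summand of $B_y*B_x$, and $\Gamma$ is a single left cell.
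\end{proof}

We put $\cE_\Gamma=P_V$ and $Q_\Gamma=Q_V$. Suppose that $P_V=\cO_\Lambda$. Since $\Theta_s\cO=0$ for all simple $s\in W_0$, we get $\Gamma\subseteq W^0$. So $\Gamma=\bc\cap W^0$ by \cite{LX88}. This justifies the statements in Subsection~\ref{sec:defs}.

\section{The Duflo morphism and the proof of Theorem~\ref{thmA}}

We keep $V$ and $\Gamma$ as above and write $P=P_V$. Let $d\in\Gamma$ be the element with $M_d=\Sigma\varepsilon$, so that $L_d=V$. Since $P$ is projective and $Q_\Gamma$ is reductive, Lemma~\ref{lem:cells} gives, for all $B_z\in\cH_\Gamma$,
\begin{equation}\label{eq:key}
\Hom(P,B_z\cdot P[n])=\begin{cases}\C&\text{if }z=d\text{ and }n=a,\\0&\text{otherwise.}\end{cases}
\end{equation}

\subsection{Extending a morphism from the slice}

\begin{lem}\label{lem:duflo}
There is a morphism $\eta\colon\one\to B_d[a]$ in $\cH$ which acts on $P$ as the projection $P\to V$.
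\end{lem}
\begin{proof}
Let $K=\IC(\bO,\Sigma\varepsilon)$, and let $j$ be the inclusion of $\cN\setminus\partial\bO$. Consider the triangle
\[
R\Gamma_{\partial\bO}K\longrightarrow K\longrightarrow Rj_*\mathcal M[-a]\longrightarrow.
\]
By \eqref{eq:IC} we have $H^n(K)=0$ for $n<a$ and $H^a(K)=R^0j_*\mathcal M$.

The dg algebra $\cA\otimes^L_{\C[\g]}\cA^{\mathrm{op}}$ lies in nonpositive degrees. Its derived category therefore has a standard $t$-structure, whose heart consists of ordinary equivariant bimodules. The unit object is $\cA$, which lies in this heart. By Theorem~\ref{fact:Bez},
\[
\Hom_\cH(\one,B_d[a])=\Hom^G_{\cA\text{-}\cA}(\cA,R^0j_*\mathcal M)=\Hom^{Z_G(e)}_{\cA_e\text{-}\cA_e}(\cA_e,\Sigma\varepsilon).
\]
Let $\eta$ correspond to the projection $\cA_e\to\Sigma\varepsilon$. Its restriction to $S$ is the projection $A\to\Sigma\varepsilon$. Tensoring with $P$ gives the claim.
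\end{proof}

Lusztig's $a$-function has the value $a$ on $\bc$ by \cite{Lus89}. So the existence of a nonzero morphism $\one\to B_d[a]$ says that $d$ is the Duflo involution of $\Gamma$, see \cite[Chapters~14--15]{Lus03}.

\subsection{Proof of Theorem~\ref{thmA}}
Put $\Phi(X)=X\cdot P$, and let $X,Y\in\cH_\Gamma$. Let $u\colon\one\to X^\vee*X$ be the unit of the duality. Since the action is monoidal, the map $f\mapsto f^\flat=(X^\vee*f)\circ u$ fits into a commutative square
\begin{equation}\label{eq:square}
\begin{array}{ccc}
\Hom_\cH(X,Y)&\xrightarrow{\ \sim\ }&\Hom_\cH(\one,X^\vee*Y)\\[2pt]
\big\downarrow\scriptstyle\Phi&&\big\downarrow\scriptstyle\Phi\\[2pt]
\Hom(X\cdot P,Y\cdot P)&\xrightarrow{\ \sim\ }&\Hom(P,(X^\vee*Y)\cdot P).
\end{array}
\end{equation}
The object $X^\vee*Y$ is a direct sum of objects $B_z[n]\in\cH_\Gamma$. By \eqref{eq:key} and Lemma~\ref{lem:duflo}, the right vertical map is onto for each summand. Hence $\Phi$ is full on $\cH_\Gamma$.

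The kernel of $\Phi$ is an ideal stable under left convolution, and it contains no $\mathrm{id}_{B_x}$ with $x\in\Gamma$. So it consists of negligible morphisms.

Conversely, let $f\colon X\to Y$ with $\Phi(f)\neq0$. Then $\Phi(f^\flat)\neq0$. Decompose $X^\vee*X$ and $X^\vee*Y$ into indecomposables. By \eqref{eq:key}, the morphisms $\Phi(u)$ and $\Phi(f^\flat)$ have nonzero components only in summands $B_d[a]$. Since $\Phi(f^\flat)=\Phi(X^\vee*f)\circ\Phi(u)$, some component
\[
B_d[a]\longrightarrow X^\vee*X\xrightarrow{\ X^\vee*f\ }X^\vee*Y\longrightarrow B_d[a]
\]
is nonzero, and hence invertible. Thus every stable ideal containing $f$ contains $\mathrm{id}_{B_d}$, and $f$ is not negligible.

So $\Phi$ induces a fully faithful functor on $\cC_\Gamma$. Lemma~\ref{lem:cells} describes its image. Finally, \eqref{eq:key} and \eqref{eq:square} show that $\dim\Ext^n(L_x,L_y)$ is the multiplicity of $B_d[a-n]$ in $B_{x^{-1}}*B_y$. As $h_{x^{-1},y,d}$ is invariant under $v\mapsto v^{-1}$, this is the stated formula.\qed

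\begin{rem}\label{rem:test}
The proof shows that $f\colon X\to Y$ is negligible if and only if all components of $X^\vee*f$ between summands $B_d[a]$ vanish. This is a finite computation with diagrams.
\end{rem}

\section{Koszul duality and the proof of Theorem~\ref{thmB}}

\subsection{Serre duality}
The canonical bundle of $\Lambda$ has a $Q$-invariant trivialization, and its weight is such that the Serre functor on graded complexes with proper support is $\{2a\}$. In particular the quadratic dual $A^!$, which is opposite to $\Ext_A^*(\Sigma,\Sigma)$, is a finite-dimensional Frobenius algebra.

\begin{lem}\label{lem:symm}
The category $\cC_\Gamma$ is symmetric of degree $2a$.
\end{lem}
\begin{proof}
Taking $Q_\Gamma$-invariants in Serre duality gives linear forms $\tau_x$ on $\Ext^{2a}(L_x,L_x)$ whose pairings are perfect. For $f\in\Ext^n(L_x,L_y)$ and $g\in\Ext^{2a-n}(L_y,L_x)$ they satisfy $\tau_x(gf)=(-1)^n\tau_y(fg)$. A nonzero morphism $B_x\to B_y[n]$ in $\cH$ has $n\equiv\ell(x)-\ell(y)\pmod 2$. By Theorem~\ref{thmA}, the forms $(-1)^{\ell(x)}\tau_x$ are as required.
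\end{proof}

\subsection{Proof of Theorem~\ref{thmB}}
Place each $L_x$ in degree zero. Since $A$ is Koszul, $\Ext^n(L_x,L_y)$ has weight $t^n$. So in the graded category
\[
\Hom(L_x,L_y\{n\}[k])=\begin{cases}\Ext^n(L_x,L_y)&\text{if }k=0,\\0&\text{otherwise.}\end{cases}
\]
By Theorem~\ref{thmA}, the additive category generated by the $L_x\{n\}$ is $\cC_\Gamma$. These objects generate the complexes supported on $\cB_e$, which therefore form the category $K^b(\cC_\Gamma)$.

The algebra $A$ is noetherian and $A^!$ is finite-dimensional. By \cite[Theorems~2.12.5 and~2.12.6]{BGS96}, the functor $N\mapsto A\otimes_\Sigma N$, with the Koszul differential, is an equivalence from the bounded derived category of finitely generated graded $A^!$-modules to that of $A$. It sends injective modules to semisimple ones and semisimple modules to projective ones, up to the shifts $\{n\}$.

The same formula defines a functor on $Q_\Gamma$-equivariant modules of weight one. This functor is fully faithful, because equivariant morphisms are the invariant ones. Its image contains all equivariant projective $A$-modules. As $A$ has finite global dimension, it is an equivalence.

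Under this equivalence the injective equivariant $A^!$-modules correspond to the sums of the $L_x\{n\}$. They are also the projective ones, since $A^!$ is Frobenius. Hence the category of finite-dimensional graded equivariant $A^!$-modules of weight one is $\Mod\cC_\Gamma$. This gives the required equivalence. The Koszul resolution over $A^!$ is equivariant, so the $\mathsf S_x$ have linear projective resolutions. That is, $\cC_\Gamma$ is Koszul.

By Serre duality, $\Hom(L_x\{n\},P\{2a\}[k])$ is dual to $\Hom(P,L_x\{n\}[-k])$. This is $\C$ if $x=d$ and $n=k=0$, and zero otherwise. So $P\{2a\}$ corresponds to $\mathsf S_d$. For the canonical cell $P=\cO_\Lambda$, and the Yoneda algebra of $\mathsf S_d$ is
\[
\bigoplus_{n,k}\Hom(\cO_\Lambda,\cO_\Lambda\{n\}[k])=\C[\Lambda]^Q=\C[S\cap\cN]^Q.
\]
This completes the proof.\qed

\subsection{Proof of Corollary~\ref{cor:cells}}
Choose $G$ such that the given group $W'$ is $W_0$ or the Coxeter subgroup of $W$. Let $\Gamma'$ be a left cell of $W'$ and $\Gamma$ the left cell of $W$ containing it. Let $z\in W'\setminus\Gamma'$, and suppose that $B_z$ is obtained from $\Gamma'$ by left convolution within $W'$. Then $z$ has larger $a$-value than $\Gamma'$ by \cite[14.2, P4, P9, P12, and Chapter~15]{Lus03}, so $z\notin\Gamma$.

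Our determination of the kernel of $\Phi$ on $\Hom(X,Y)$ used only convolution with $X^\vee$. It therefore applies verbatim within $W'$. So $\cC_{\Gamma'}$ is a full subcategory of $\cC_\Gamma$, and it is symmetric by Lemma~\ref{lem:symm}.

In the affine case $\Gamma$ is the union of the translates of $\Gamma'$ by the elements of length zero. These lie on different components of the affine flag variety. Hence $\cC_{\Gamma'}$ is a direct factor of $\cC_\Gamma$, and so it is Koszul.\qed

\section{Even nilpotent elements and the proof of Theorem~\ref{thmC}}

In this section $\Gamma=\bc\cap W^0$. We factor $\Phi$ as $\Psi(X)=X\cdot\cO_{\tN}$ followed by restriction to $\Lambda$, and we find the kernel in stages.

\subsection{The antispherical category}
We need one more known result, which is used only in this section.

\begin{fact}\label{fact:AB}
The functor $\Psi\colon\cH\to D^b\Coh^G(\tN)$ is full. Its kernel consists of the morphisms that factor through sums of shifts of the $B_x$ with $x\notin W^0$. The objects $\Psi(B_x)$, $x\in W^0$, have $\C^*$-equivariant lifts $E_x$, with $E_1=\cO$, such that $\Ext_G^n(E_x,E_y)$ has weight $t^n$.
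\end{fact}

Indeed, under the equivalence of \cite{AB09} the functor $\Psi$ is Iwahori--Whittaker averaging \cite{Bez16}, whose effect on $\cH$ is described in \cite[\S11]{RW18}. The last assertion is purity, since Frobenius corresponds to dilation; see \cite{Bez06} and \cite[\S6]{BM13}.

Let $U\subseteq\cN$ be the union of the orbits whose closure contains $e$. It is open, and $\bO$ is closed in it. Write $\widetilde U$ for its preimage in $\tN$. In the next three lemmas all morphisms are graded and equivariant.

\begin{lem}\label{lem:open}
If a morphism $\cO\to E_z\{n\}$ vanishes on $\widetilde U$, then it factors through a sum of objects $E_x\{k\}$ with $e\notin\overline\bO_x$.
\end{lem}
\begin{proof}
The equivariant derived category of $\widetilde U$ is the quotient of that of $\tN$ by the complexes supported outside $\widetilde U$. So the morphism factors through such a complex $K$.

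As $\cO$ is a summand of $\cE$, the $\cA$-module $E_x$ is a summand of $\IC(\bO_x,M_x)$, namely the minimal extension of $L_x$. Apply Lemma~\ref{lem:cells} to every orbit. It shows that the twists of the $E_x$ are all the simple graded equivariant perverse coherent $\cA$-modules. The perverse $t$-structure is bounded, its heart has finite length, and it is compatible with supports \cite{ArB10}. So $K$ lies in the triangulated category generated by the $E_x\{k\}$ with $e\notin\overline\bO_x$.

By the purity in Theorem~\ref{fact:AB}, the triangulated category generated by all $E_x\{k\}$ is the homotopy category of their additive hull. There $K$ is represented by a complex of objects of the required kind, while $\cO$ and $E_z\{n\}$ are complexes concentrated in degree zero. Hence the morphism factors through the term $K^0$.
\end{proof}

\subsection{From the open set to the slice}

\begin{lem}\label{lem:normal}
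If $z\in\Gamma$ lies in the Coxeter subgroup of $W$, then $E_z|_\Lambda\cong L_z\{-a\}$.
\end{lem}
\begin{proof}
For $x\in\Gamma$ write $E_x|_\Lambda=L_x\{-a\}\otimes t^{k_x}$. By purity, $\Psi(\eta)$ is a graded morphism $\cO\to E_d\{a\}$. It is nonzero on $\Lambda$, so $k_d=0$. By Theorem~\ref{thmA}, every element of $\Ext^n(L_x,L_y)$ is restricted from $\tN$. Comparing weights, we get $k_x=k_y$ whenever $\Ext^*(L_x,L_y)\neq0$.

We can join $d$ to $z$ inside $\Gamma$ by steps $x\to y$ in which $B_y$ is a summand of $B_s*B_x$ for an affine simple reflection $s$. For such a step,
\[
0\neq\Ext^*(B_s\cdot L_x,L_y)=\Ext^*(L_x,B_s\cdot L_y)=\Ext^*(L_x,L_y[1]\oplus L_y[-1]).
\]
Hence $k_z=k_d=0$.
\end{proof}

\begin{lem}\label{lem:slice}
Let $e$ be even and let $z$ be as in Lemma~\ref{lem:normal}. A morphism $\cO\to E_z\{n\}$ which vanishes on $\Lambda$ vanishes on $\widetilde U$.
\end{lem}
\begin{proof}
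By \eqref{eq:IC} and Lemma~\ref{lem:normal}, the direct image of $E_z\{a\}$ on $U$ is an equivariant vector bundle on $\bO$. Its fiber at $e$ is $N=\Gamma(\Lambda,L_z)$, on which $\C^*$ acts trivially. The stabilizer of $e$ in $G\times\C^*$ is $Z^u\rtimes(Q\times\C^*)$. With $j=n-a$ and $\mathfrak z=\mathrm{Lie}\,Z^u$ we obtain
\[
\Hom_{\widetilde U}(\cO,E_z\{n\})=\bigl(H^j(\mathfrak z,N)\otimes t^{-j}\bigr)^{Q\times\C^*}.
\]
Since $e$ is even, all eigenvalues of $h$ on $\mathfrak z$ are at least $2$. So the weights of $\C^*$ on $\bigwedge^j\mathfrak z^*\otimes N$ are at least $2j$, and the displayed space vanishes unless $j=0$. For $j=0$ it is $N^{Z_G(e)}$, and restriction to $\Lambda$ is the inclusion into $N^Q$.
\end{proof}

\subsection{Proof of Theorem~\ref{thmC}}
Let $\mathcal I$ be the ideal of morphisms in $\cH$ which factor as in the theorem. It is stable under left convolution, and $\Phi$ kills it. By Theorem~\ref{thmA} it remains to show that $\Phi(f)=0$ implies $f\in\mathcal I$ for morphisms $f$ in $\cH_\Gamma$.

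The map $f\mapsto f^\flat$ and its inverse preserve stable ideals. By \eqref{eq:square} it is therefore enough to treat morphisms $f\colon\one\to B_z[n]$ with $B_z\in\cH_\Gamma$. If $z\notin\Gamma$, then $e\notin\overline\bO_z$ by the proof of Lemma~\ref{lem:cells}, so $f\in\mathcal I$. If $z$ is not in the Coxeter subgroup, then $f=0$.

In the remaining case, $\Psi(f)$ is a graded morphism $\cO\to E_z\{n\}$ which vanishes on $\Lambda$. By Lemmas~\ref{lem:slice} and~\ref{lem:open}, it factors through a sum of objects $E_x\{k\}$ with $e\notin\overline\bO_x$. By Theorem~\ref{fact:AB}, this factorization lifts to $\cH$ up to an element of $\ker\Psi\subseteq\mathcal I$. Hence $f\in\mathcal I$.\qed

\begin{rem}
Evenness cannot be dropped. Let $e$ be minimal in $\mathfrak{sl}_3$, so that $d=s_0$, and let $x=s_0s_2s_1s_0\in\Gamma$. There is a nonzero morphism $B_{s_0}\to B_x[1]$. It is negligible because $h_{s_0,x,s_0}=0$. For degree reasons it factors through no other indecomposable objects.
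\end{rem}

\section{Partial flag varieties and the proof of Theorem~\ref{thmD}}

We now replace $\cE_\Gamma$ by the structure sheaf of a Lagrangian subvariety, and $\cH$ by the subcategory $\cH_0$ belonging to $W_0$. Projectivity is replaced by a bound on torus weights.

\subsection{Fixed points and weights}
Let $\mathfrak b$ be the standard Borel subalgebra and $\mathfrak n_J$ the nilradical of the standard parabolic subalgebra of type $J$. Take $e$ to be the sum of the simple root vectors for $J$. Choose the triple in $\mathrm{Lie}\,G_J$ with $h$ in the standard Cartan subalgebra. Put $H=T_J\times\C^*$, and fix a cocharacter $\nu$ of $T_J$ which is positive on $\mathfrak n_J$.

Let ${}^JW$ be the set of $w\in W_0$ which are shortest in $W_Jw$. The only $\nu$-fixed point of $S\cap\cN$ is $e$, and $e$ lies in a unique Borel subalgebra of $\mathrm{Lie}\,G_J$. So the $\nu$-fixed points of $\Lambda$ are the points $p_w=(e,w\mathfrak b)$ with $w\in{}^JW$. We have $p_w\in D_s$ if and only if $w(\alpha_s)$ is not a simple root of $G_J$, that is, if and only if $ws\in{}^JW$. In that case the fiber of $\pi$ through $p_w$ has the two fixed points $p_w$ and $p_{ws}$. Its tangent weight is $\nu$-positive at the point with the longer label.

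Consider the closed affine subspace
\[
F=\bigl(e+(\g^{e^-}\cap\mathfrak n_J)\bigr)\times\{\mathfrak b\}\subseteq\Lambda.
\]
Its dimension is $(\dim\g^e-\mathrm{rk}\,\g)/2=a$, and its tangent weights at $p_1$ are $\nu$-positive. The symplectic form is $\nu$-invariant, so the normal space $N_F$ at $p_1$ has $\nu$-negative weights. Let $\delta=\det N_F$, a character of $H$.

\begin{defi}
We call $\cG\in D^b\Coh^H(\Lambda)$ \emph{bounded} if, for every $w\in{}^JW$, all $\nu$-weights on the cohomology of
\[
\cG|_{p_w}\otimes\delta\otimes t^{\ell(w)}[-a]
\]
are nonpositive. We write $\varphi_w(\cG)$ for the part of $\nu$-weight zero. A complex of $H$-modules is \emph{pure} if it is a finite sum of objects $\C\{n\}$.
\end{defi}

The fiber of $\cO_F$ at $p_1$ is $\bigoplus_j\bigwedge^jN_F^*[j]$. So $\cO_F$ is bounded, with $\varphi_1(\cO_F)=\C$ and $\varphi_w(\cO_F)=0$ for $w\neq1$.

\begin{lem}\label{lem:homF}
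If $\cG$ is bounded, then the ordinary $\RHom(\cO_F,\cG)$ has nonpositive $\nu$-weights, and its part of weight zero is $\varphi_1(\cG)$.
\end{lem}
\begin{proof}
We have $\RHom(\cO_F,\cG)=R\Gamma(F,\cG|_F)\otimes\delta[-a]$. The minimal equivariant free resolution of $\cG|_F$ has terms $\C[F]\otimes H^j(\cG|_{p_1})$. All $\nu$-weights of $\C[F]$ are negative, except on the constants.
\end{proof}

\begin{lem}\label{lem:recursion}
If $\cG$ is bounded, then so is $\Theta_s\cG$. We have $\varphi_w(\Theta_s\cG)=0$ if $ws\notin{}^JW$. If $y<x=ys$ both lie in ${}^JW$, there is a triangle
\[
\varphi_y(\cG)\{-1\}\longrightarrow\varphi_y(\Theta_s\cG)\longrightarrow\varphi_x(\cG)\longrightarrow,
\]
and $\varphi_x(\Theta_s\cG)\cong\varphi_y(\Theta_s\cG)\{1\}$.
\end{lem}
\begin{proof}
The complex $\Theta_s\cG$ is supported on $D_s$, which settles the first case. For the second, let $C$ be the fiber of $\pi$ through $p_x$ and $p_y$. Its tangent characters there are $\beta$ and $\beta^{-1}$, with $\beta$ positive on $\nu$. Twisting $\cO(\rho)$ by a character does not change \eqref{eq:theta}. So we may assume that its fiber is trivial at $p_y$, and hence is $\beta$ at $p_x$.

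Put $\cG'=\cG\otimes\delta[-a]$ and $R=R\Gamma(C,\cG'\otimes\cO(\rho)\otimes\omega_C)$. We compute $R$ from the sections over $C\setminus\{p_y\}$ and the local cohomology at $p_y$. These are filtered with subquotients $\cG'|_{p_x}\otimes\beta^{-k}$ and $\cG'|_{p_y}\otimes\beta^{-k}[-1]$ respectively, where $k\geq0$. So $R$ has nonpositive $\nu$-weights, and the parts of weight zero form a triangle
\[
(\cG'|_{p_y})^0[-1]\longrightarrow R^0\longrightarrow(\cG'|_{p_x})^0\longrightarrow.
\]
The conormal bundle of $D_s$ has the characters $\beta^{-1}t^{-2}$ at $p_y$ and $\beta t^{-2}$ at $p_x$. By \eqref{eq:theta}, the fiber of $\Theta_s\cG'$ is therefore an extension of
\[
R\otimes t\ \text{ and }\ R\otimes\beta^{-1}t^{-1}[1]\quad\text{at }p_y,\qquad
R\otimes\beta^{-1}t\ \text{ and }\ R\otimes t^{-1}[1]\quad\text{at }p_x.
\]
All $\nu$-weights are nonpositive, and the parts of weight zero are $R^0\otimes t$ and $R^0\otimes t^{-1}[1]$. Twisting by $t^{\ell(y)}$ and $t^{\ell(x)}=t^{\ell(y)+1}$ gives the claim.
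\end{proof}

\subsection{Comparison with parabolic category $\cO$}
Recall that $\Perv(G^\vee/P^\vee_J)$ is equivalent to the principal block of the parabolic category $\cO$ of type $J$ for $\g^\vee$, see \cite[\S3.5]{BGS96}. Let $\Delta_w$, $w\in{}^JW$, be its parabolic Verma modules. The module $\Delta=\Delta_1$ is projective and is induced from the trivial representation.

By Soergel's theory \cite{Soe90}, $\cH_0$ acts on this block by projective functors $\theta_X$. Let $\cP$ be the quotient of $\cH_0$ by the smallest ideal which is stable under left convolution and contains $\Hom(\one,\one[n])$ for $n>0$ and $\mathrm{id}_{B_s}$ for $s\in J$. Then $X\mapsto\theta_X\Delta$ identifies $\cP$ with the category of graded projective modules. For a projective module $M$, the Verma multiplicities satisfy
\begin{equation}\label{eq:verma}
(\theta_sM:\Delta_w)=\begin{cases}(M:\Delta_w)+(M:\Delta_{ws})&\text{if }ws\in{}^JW,\\0&\text{otherwise,}\end{cases}
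\end{equation}
and $\dim\Hom(\Delta,M)=(M:\Delta)$.

\begin{prop}\label{prop:ff}
The assignment $X\mapsto X\cdot\cO_F$ induces a fully faithful functor $\cP\to D^b\Coh^{T_J}(\Lambda)$.
\end{prop}
\begin{proof}
An extension of pure complexes splits, for reasons of weight. By Lemma~\ref{lem:recursion}, every complex $\Theta_{s_k}\cdots\Theta_{s_1}\cO_F$ is therefore bounded, all its $\varphi_w$ are pure, and their dimensions obey the recursion \eqref{eq:verma}. Boundedness and these dimensions depend only on the $T_J$-equivariant structure. The products of the $B_s$ and their shifts span the split Grothendieck group of $\cH_0$, so
\begin{equation}\label{eq:dims}
\dim\varphi_w(X\cdot\cO_F)=(\theta_X\Delta:\Delta_w)\qquad\text{for all }X\in\cH_0.
\end{equation}

By Lemma~\ref{lem:homF} we have $\Ext^*_{T_J}(\cO_F,\cO_F)=\C$. For $s\in J$ the divisor $D_s$ misses $F$, so $B_s\cdot\cO_F=0$. Hence the functor factors through $\cP$. By adjunction, Lemma~\ref{lem:homF} and \eqref{eq:dims},
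\[
\dim\Ext^*_{T_J}(X\cdot\cO_F,Y\cdot\cO_F)=(\theta_{X^\vee*Y}\Delta:\Delta)=\dim\Hom(\theta_X\Delta,\theta_Y\Delta).
\]
So it suffices to prove that the functor is faithful.

Its kernel gives an ideal $I$ in the category of projective modules which is stable under projective functors. Suppose that $I\neq0$. By adjunction, $I$ contains a nonzero morphism $f\colon M\to\Delta$. The module $\Delta$ is free of rank one over the enveloping algebra of the opposite nilradical, which is a noetherian domain. So $\mathrm{coker}f$ has smaller Gelfand--Kirillov dimension than $\Delta$.

Choose a simple subquotient $L$ of $\Delta$ with the same Gelfand--Kirillov dimension as $\Delta$, and a projective functor $\theta$ such that $\theta\Delta$ is the projective cover of $L$. Projective functors are exact and do not raise this dimension. So $L$ is not a quotient of $\mathrm{coker}\,\theta f$, and $\theta f$ is a split surjection. Thus $\mathrm{id}_{\theta\Delta}\in I$. But by \eqref{eq:dims} our functor kills no nonzero projective module. This is a contradiction.
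\end{proof}

\subsection{Proof of Theorem~\ref{thmD}}
Let $\cP'\subseteq D^b\Coh^H(\Lambda)$ be the additive category generated by the summands of all $\Theta_{s_k}\cdots\Theta_{s_1}\cO_F\{n\}$. The $\Theta_s$ are self-adjoint. So Lemmas~\ref{lem:homF} and~\ref{lem:recursion} show that the $T_J$-equivariant $\RHom$ between objects of $\cP'$ is pure. It follows that $\Hom(\cP',\cP'[k])=0$ for $k\neq0$, and that forgetting the $\C^*$-action is fully faithful on $\cP'$. By Proposition~\ref{prop:ff} we get $\cP\cong\cP'$, with the grading shift corresponding to $\{1\}$. Since $\Perv(G^\vee/P_J^\vee)$ has finite global dimension, we obtain the embedding
\[
D^b\Perv^{\mathrm{gr}}(G^\vee/P_J^\vee)=K^b(\cP)\cong K^b(\cP')\subseteq D^b\Coh^H(\Lambda).
\]
The statement about the endomorphism algebra is Proposition~\ref{prop:ff}.

Now let $e$ be special, and let $w_0$ and $w_J$ be the longest elements of $W_0$ and $W_J$. By \cite{Irv85}, the indecomposable projective-injective modules are the $\theta_{B_x}\Delta$ with $x$ in the left cell of $w_0w_J$. The two-sided cell of $w_J$ corresponds to the Richardson orbit for $J$, and multiplication by $w_0$ corresponds to Lusztig--Spaltenstein duality. This Richardson orbit is the dual of the orbit of $e$; see \cite{Spa82}, \cite{BV85}, \cite{Lus89}. The duality is an involution on special orbits, so $x\in\bc$.

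Therefore $B_x\cdot\cO_F=M_x\otimes^L_A\cO_F[-a]$ is a complex of $\Sigma$-modules, and hence a direct sum of shifts of simple exotic sheaves. It is indecomposable by Proposition~\ref{prop:ff}, so there is only one summand. As $T_J$ is a torus, this summand remains simple when the equivariant structure is forgotten.

By adjunction and Lemma~\ref{lem:homF}, the ordinary Ext groups between two such objects have nonpositive $\nu$-weights. By Serre duality these weights are also nonnegative. So the Ext groups coincide with their part of $\nu$-weight zero. That part is pure, so $T_J$ acts trivially on it.\qed

\end{document}
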